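\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{assumpintro}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\E{\mathbb{E}}
\newcommand\cD{\mathcal{D}}
\newcommand\cE{\mathcal{E}}
\newcommand\cG{\mathcal{G}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cR{\mathcal{R}}
\newcommand\cS{\mathcal{S}}
\newcommand\cU{\mathcal{U}}
\newcommand\cX{\mathcal{X}}
\newcommand\sG{\mathsf{G}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\tr{\operatorname{tr}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
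\newcommand\Unif{\textsc{Unif}}
\newcommand\tn[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\title{Onsager's exponents for the Ising model on s-embeddings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Ising model on an arbitrary s-embedding with uniformly bounded geometry has the spin exponents of the square lattice at a typical vertex. No periodicity, flatness, or convergence of the associated s-surface is assumed. Namely, the one-arm probability, the critical two-point function, and the spontaneous magnetization lie within a factor~$\lambda$ of $R^{-1/8}$, $|u-v|^{-1/4}$, and $(\beta-1)^{1/8}$, except for a proportion $O(\lambda^{-c})$ of vertices or pairs of vertices. At every vertex, the spontaneous magnetization is comparable to the critical one-arm probability at distance $(\beta-1)^{-1}$. The proof combines a second-order expansion for Dirac operators on Lipschitz surfaces with square function estimates.
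\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context and related works}
Chelkak's s-embeddings~\cite{Ch} attach an Ising model to each tiling of the plane by tangential quadrilaterals. If the tiles have uniformly bounded geometry, then this model is critical in the sense of percolation theory. Mahfouf~\cite{Ma-RSW} proved RSW estimates for it, and Chelkak and Wei~\cite{CW} recently extended them to domains with arbitrarily rough boundaries. Crossing estimates show that spin correlations decay polynomially but do not identify the power. For the same reason, the spin correlations discussed in~\cite[Section~1.1]{CW} are normalized by one-arm probabilities, whose size is left undetermined. This leaves open a basic question: do the critical models produced by s-embeddings have Onsager's exponent~$\frac18$?

The answer is classical on the square lattice~\cite{Yang,Wu}, and sharp asymptotics on isoradial graphs are due to Chelkak, Izyurov, and Mahfouf~\cite{CIM}. On doubly periodic graphs, Mahfouf~\cite{Ma-per} proved the convergence of spin correlations with a normalizing factor $R^{-1/8+o(1)}$. In all these critical examples, the surface in the Minkowski space~$\R^{2,1}$ associated with the tiling stays at a bounded distance from a plane. Beyond the flat case, convergence is known for FK interfaces on maximal surfaces~\cite{Park} and for fermions and energy densities~\cite{Ma-qc}.

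In general this surface is only Lipschitz. Its mean curvature, which plays the role of the mass~\cite[Section~2.7]{Ch}, can be of order~$1/r$ at every scale~$r$ around a given vertex. Then there is no conformally invariant limit to appeal to, and the exponent at that vertex need not be~$\frac18$; see Remark~\ref{rem:defect}. We show that such vertices are rare in every s-embedding. At a typical vertex the exponent is~$\frac18$, and the corrections coming from all scales add up to a bounded factor.

\subsection{Definition of the model and main results}
Let $\cS$ be an s-embedding, that is, an edge-to-edge tiling of~$\C$ by tangential quads. Its vertices split into the primary class~$G^\bullet$ and the dual class~$G^\circ$, and we identify them with their positions. For a quad $z=(v_0^\circ v_0^\bullet v_1^\circ v_1^\bullet)$ with half-angles~$\phi_{zv}$, define $\theta_z\in(0,\frac\pi2)$ and $J_z>0$ by
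\begin{equation}\label{eq:weights}
\tan^2\theta_z=\frac{\sin\phi_{zv_0^\bullet}\sin\phi_{zv_1^\bullet}}{\sin\phi_{zv_0^\circ}\sin\phi_{zv_1^\circ}}\,,\qquad \tanh 2J_z=\sin\theta_z .
\end{equation}
The Ising model at inverse temperature~$\beta$ has spins on~$G^\bullet$ and the coupling $\beta J_z$ between $v_0^\bullet$ and~$v_1^\bullet$. For $\beta=1$, its FK representation is the model studied in~\cite{CW}. We work under the hypothesis of that paper.

\begin{assumpintro}[\Unif]
For some $c_0>0$, all edges of~$\cS$ have lengths in $[c_0,c_0^{-1}]$ and all half-angles are at least~$c_0$.
\end{assumpintro}

Constants $c,C>0$ and those implicit in $\lesssim$, $\asymp$, $O(\cdot)$ depend on~$c_0$ only. We write $B(x,r)$ for a Euclidean disc. The only crossing estimate that we need is the following.

\begin{theorem}[RSW, \cite{Ma-RSW}]\label{thm:RSW}
Let $\beta=1$ and $r\ge C$. Under any boundary conditions, the annulus $B(x,2r)\smallsetminus B(x,r)$ contains an open circuit surrounding $B(x,r)$ with probability at least~$c$.
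\end{theorem}

Let $\pi_1(v,R)$ be the probability that $v\in G^\bullet$ is connected to the wired boundary of $B(v,R)$ at $\beta=1$. Equivalently, this is the magnetization at~$v$ when all spins outside the disc equal~$+1$. Let $M_\beta(v)$ be the magnetization at~$v$ in the infinite-volume plus state. Our main result is the following theorem.

\begin{theorem}\label{thm:main}
Let $\cS$ satisfy \Unif. For all $R,\lambda\ge1$ and each disc~$B$ of radius at least~$R$,
\begin{equation}\label{eq:main}
\#\big\{v\in G^\bullet\cap B:\ R^{\frac18}\pi_1(v,R)\notin[\lambda^{-1},\lambda]\big\}\ \le\ C\lambda^{-c}\operatorname{Area}(B).
\end{equation}
For $\beta\in(1,2]$ and $R=(\beta-1)^{-1}$, the same estimate holds with $(\beta-1)^{-\frac18}M_\beta(v)$ in place of $R^{\frac18}\pi_1(v,R)$.
\end{theorem}

The two assertions are linked by Kesten's scaling relation with correlation length exponent~$1$, which holds without exceptions.

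\begin{theorem}\label{thm:kesten}
For all $v\in G^\bullet$ and $\beta\in(1,2]$ one has $M_\beta(v)\asymp\pi_1(v,(\beta-1)^{-1})$.
\end{theorem}

For relations of this kind on~$\mathbb Z^2$ see~\cite{Kesten,DM}. On s-embeddings, the persistence of RSW estimates up to the scale $|\beta-1|^{-1}$ was shown in~\cite{Ma-near}. For circle patterns, the phase transition at $\beta=1$ was established by Lis~\cite{Lis}.

\begin{corollary}\label{cor:two-point}
Let $\beta=1$ and $R,\lambda\ge1$. In each disc of radius~$R$, all but $C\lambda^{-c}R^4$ pairs of distinct vertices $u,v\in G^\bullet$ satisfy
\[
\lambda^{-1}|u-v|^{-\frac14}\ \le\ \E[\sigma_u\sigma_v]\ \le\ \lambda|u-v|^{-\frac14}.
\]
\end{corollary}

\begin{remark}\label{rem:defect}
Exceptional vertices have to be allowed. Change the critical couplings of the square lattice slightly along one row. The solution of the propagation equation~\eqref{eq:prop} that is periodic along this row is then uniformly close to the original one, so the new model has an s-embedding satisfying \Unif. According to the computations of Bariev~\cite{Bar} and McCoy--Perk~\cite{MP}, the spin exponent on the row varies continuously with the strength of the defect. We do not use this fact below.
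\end{remark}

\begin{remark}
We do not compute the constant~$c$ in~\eqref{eq:main}. For averaged quantities such as the susceptibility, our results therefore give only the expected lower bounds.
\end{remark}

\subsection{Organization of the paper and key ingredients of the proof}
In Section~\ref{sec:setup} we deform the couplings so that the fermions acquire a constant mass~$m$. The logarithmic derivative of the magnetization in~$m$ turns out to be close to a functional~$\cE$ of the surface viewed at scale~$1/m$ around~$v$. We call~$\cE$ the \emph{local exponent}. It is the trace of the difference of two Green operators, with and without branching at~$v$. The description of spin correlations by Dirac operators with monodromy goes back to Sato, Miwa, and Jimbo (see~\cite{Pal}), and a variational approach to their discrete versions was developed by Dub\'edat~\cite{Dub}. For a plane, the identity $\cE=\frac18$ is an instance of the sum rule of~\cite{DSC}.

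The central estimate is Proposition~\ref{prop:expansion}: the difference $\cE-\frac18$ is a linear functional of the surface, up to an error that is \emph{quadratic} in an averaged distance to a plane. By the principle behind Dorronsoro's theorem~\cite{Dor}, such squared distances are summable over scales at most points of a Lipschitz graph. The linear terms need not be absolutely summable, but they cancel as in a paraproduct~\cite{CM}. Section~\ref{sec:sum} carries out this summation and proves the theorems.

The estimates stated in Section~\ref{sec:setup} are proved in Section~\ref{sec:proofs}. No explicit lattice kernels are available near the branching point. In their place we use a discrete coercivity inequality, which holds on a subspace of codimension one, and the antisymmetry of fermionic correlations, which controls the remaining direction. Local regularity lemmas are collected in the Appendix.

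\section{Massive deformations and the local exponent}\label{sec:setup}

\subsection{S-surfaces and massive deformations}
The s-surface of~$\cS$ is the graph of the function~$\cQ$ defined by $\cQ(v^\bullet)-\cQ(v^\circ)=|v^\bullet-v^\circ|$ for adjacent vertices. Under \Unif, there is $\kappa=\kappa(c_0)<1$ such that $|\cQ(v)-\cQ(v')|\le\kappa|v-v'|+C$; see~\cite[Section~2.1]{CW}. Hence $\vartheta(x):=\inf_v(\cQ(v)+\kappa|x-v|)$ satisfies
\begin{equation}\label{eq:theta}
\|\nabla\vartheta\|_\infty\le\kappa,\qquad |\cQ-\vartheta|\lesssim1\ \text{ on }G^\bullet\cup G^\circ .
\end{equation}
Below, $\vartheta$ may be any function with these two properties.

List the sides of a quad~$z$ counterclockwise as $e_0,e_1,e_2,e_3$, so that $e_0$ and $e_2$ run from a dual vertex to a primary one. Let $\cX_k$ be a square root of the vector $v^\bullet-v^\circ$ of the side~$e_k$. Choose the signs so that, from each side to the next, $\arg\cX_k$ drops by the half-angle between them. The number $\Delta_z:=\Im(\cX_0\overline{\cX}_2)$ and the area~$|z|$ are both comparable to~$1$.

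Given small \emph{masses} $m=(m_z)$, $m_z\ge0$, we replace $\theta_z$ in the formula for~$J_z$ by
\begin{equation}\label{eq:mass}
\theta_z':=\theta_z+2\arctan\nu_z,\qquad \nu_z:=\frac{m_z|z|}{4\Delta_z}\,.
\end{equation}
The new couplings satisfy $\partial J_z/\partial m_z\asymp1$. Let $M(v;m)$ be the magnetization at~$v$ in their plus state. The small constant $\varepsilon=\varepsilon(c_0)$ in the next definition is fixed in Section~\ref{sec:proofs}.

\begin{definition}
Let $\ell:\C\to[\varepsilon^{-1},\infty)$ be bounded and $\varepsilon$-Lipschitz. The masses~$m$ are \emph{admissible} at~$v$ with scale~$\ell$ if $0\le m_z\ell(z)\le2$ for all~$z$, and $|m_z\ell(z)-1|\le\varepsilon$ outside $B(v,\varepsilon\ell(v))$.
\end{definition}

\begin{lemma}\label{lem:positive}
Let $x\in G^\circ$ and suppose that $m_z\ge m_0>0$ in $B(x,r)$. Then the dual cluster of~$x$ leaves $B(x,r)$ with probability at most $C\exp(-cm_0r^c)$. Consequently, $M(v;m)>0$ for admissible masses, and $M(v;\varepsilon)\ge c$ for the constant mass~$\varepsilon$.
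\end{lemma}

\begin{proof}
For $s\in[0,m_0]$, let $\mu_s$ be the law of the dual configuration in $B(x,r)$ with constant mass~$s$ and dual-wired boundary. Let $A_k(y)$ be the event that $y$ is connected to graph distance~$k$, and let $n=\lfloor cr\rfloor$ with $c$ small. For monotonic measures on finite graphs, \cite[Lemma~3.2]{DRT} states that
\[
\sum_e\operatorname{Cov}_{\mu_s}(\mathbf 1_{A_n(x)},\omega_e)\ \ge\ \frac{n\,\mu_s[A_n(x)]\,(1-\mu_s[A_n(x)])}{4\max_y\sum_{k<n}\mu_s[A_k(y)]}\,,
\]
where $y$ ranges over the graph ball of radius~$n$ around~$x$. Theorem~\ref{thm:RSW} and monotonicity give $\mu_s[A_k(y)]\lesssim(1+k)^{-c}$. Thus $\partial_s\log\mu_s[A_n(x)]\le-cn^c$ for large~$n$, which proves the first claim. A union bound now excludes large dual circuits around~$v$ with probability at least~$\frac12$. The small ones are excluded by opening all edges near~$v$ and using the FKG inequality.
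\end{proof}

\subsection{Dirac operators on Lipschitz surfaces}
All linear algebra is over~$\R$. We set $\langle f,g\rangle=\Re\int f\overline g$, write $\|\cdot\|$ for the $L^2$ norm, and let $(f\otimes g)h=f\langle g,h\rangle$. A \emph{twisted} function is a function on the double cover of $\C\smallsetminus\{0\}$ with opposite values on the two sheets. In both the usual and the twisted setting, $H$ is the Sobolev space with norm $\|u\|_H^2=\|\nabla u\|^2+\|u\|^2$ and $H^*$ is its dual. Twisted functions have half-integer angular frequencies, which gives the Hardy inequality
\begin{equation}\label{eq:hardy}
\|u/|x|\|\le2\|\nabla u\|.
\end{equation}
In particular, smooth twisted functions supported away from~$0$ are dense in~$H$.

For a $\kappa$-Lipschitz function~$\vartheta$, define the antisymmetric operator
\begin{equation}\label{eq:D}
\cD u:=-2i\,\partial\overline u+\{u,\vartheta\}-iu,\qquad \{u,\vartheta\}:=\partial_1u\,\partial_2\vartheta-\partial_2u\,\partial_1\vartheta .
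\end{equation}
Its massless part $(\cD+i)u$ is the exterior derivative of the form $\overline u\,d\overline x+u\,d\vartheta$. The operator~$\cD$ maps $H$ to $L^2$ and, by duality, $L^2$ to~$H^*$.

\begin{lemma}\label{lem:cont}
In both settings, $\|\cD u\|\ge(1-\kappa)\|u\|_H$. On usual functions, $\cD:H\to L^2$ is onto. On twisted functions, its range is a hyperplane~$\varphi^\perp$.
\end{lemma}

\begin{proof}
For $\vartheta=0$ one has $\|\cD u\|=\|u\|_H$, since the Jacobian of~$u$ and $\overline\partial(u^2)$ integrate to zero. As $|\{u,\vartheta\}|\le\kappa|\nabla u|$, the inequality follows. The codimension of the range is therefore constant along the path $s\vartheta$, $s\in[0,1]$, and we compute it for $\vartheta=0$. A function $\varphi\in L^2$ orthogonal to the range solves $2\overline\partial\varphi=-\overline\varphi$, hence $\Delta\varphi=\varphi$. In the usual setting this forces $\varphi=0$. In the twisted one, separation of variables gives $\varphi=(A_1x^{-1/2}+A_2\overline x^{-1/2})e^{-|x|}$. The first-order equation holds exactly when $A_1\in\R$ and $A_2=0$.
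\end{proof}

We will often use the following observation: for an antisymmetric operator~$Z$ on a real Hilbert space,
\begin{equation}\label{eq:trick}
\|Zf\|\le A\|f\|\ \text{ on a hyperplane}\quad\Longrightarrow\quad\|Z\|\le2A.
\end{equation}
Indeed, the unit normal~$n$ satisfies $\langle Zn,n\rangle=0$ and $\langle Zn,f\rangle=-\langle n,Zf\rangle$.

Let $\cG:=\cD^{-1}$ on usual functions. On twisted functions, let $\cG^\times$ be the unique \emph{antisymmetric} operator on~$L^2$ that equals $\cD^{-1}$ on~$\varphi^\perp$. It is bounded by~\eqref{eq:trick}, and $\cD\cG^\times f=f$ in~$H^*$ for all~$f$.

On a disc that does not contain~$0$, we identify twisted functions with usual ones. There the range of the antisymmetric operator $\cG^\times-\cG$ consists of solutions of $\cD u=0$, so its kernel $E(x,y)$ is H\"older continuous by Lemma~\ref{lem:nuclear}. The antisymmetric matrix $E(x,x)$ acts on~$\C$ as multiplication by $i\gamma(x)$ with $\gamma(x)\in\R$.

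\begin{definition}
The \emph{local exponent} of~$\vartheta$ is $\cE(\vartheta):=\int_\C\gamma(x)\,dx$.
\end{definition}

\subsection{Three key estimates}
The first proposition bounds the influence of one coupling on the magnetization.

\begin{proposition}\label{prop:influence}
Let $m$ be admissible at~$v$ with scale~$\ell$, and let $d=1+|z-v|$. Then
\[
\Big|\frac{\partial\log M(v;m)}{\partial m_z}\Big|\ \lesssim\ \frac1{\ell(z)}\min\Big\{\Big(\frac{\ell(z)}d\Big)^{\frac32},\Big(\frac{\ell(z)}d\Big)^3\Big\}.
\]
Similarly, $|\gamma(x)|\lesssim\min\{|x|^{-\frac32},|x|^{-3}\}$, so $\cE$ is well defined and bounded.
\end{proposition}

\begin{proof} See Section~\ref{subsec:green}. \end{proof}

\begin{remark}\label{rem:chain}
This justifies the chain rule for $\log M$ along masses $1/\ell_s$, where $\ell_s$ is increasing and uniformly Lipschitz in~$s$. Indeed, on a short interval $[s_0,s_1]$, change the masses in $B(v,n)$ only and keep them equal to $1/\ell_{s_0}$ elsewhere. These masses are admissible with scale~$\ell_{s_0}$ and decrease to $1/\ell_s$ as $n\to\infty$. Plus-state correlations are continuous under decreasing limits of couplings, so dominated convergence applies.
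\end{remark}

Write $\vartheta_{x,t}(y):=t^{-1}\vartheta(x+ty)$. From now on, $a>0$ is a small exponent that we may decrease finitely many times.

\begin{proposition}\label{prop:compare}
For the constant mass $m=1/t$ with $t\ge\varepsilon^{-1}$, and for $|x-v|\lesssim1$,
\[
m\,\frac{d}{dm}\log M(v;m)=\cE(\vartheta_{x,t})+O(t^{-a}).
\]
\end{proposition}

\begin{proof} See Section~\ref{subsec:compare}. \end{proof}

Cover $\C\smallsetminus\{0\}$ by \emph{Whitney discs} $B=B(x_B,r_B)$ with $r_B=|x_B|/100$, using boundedly many in each dyadic annulus. For $s\in(\frac12,1)$ and a Lipschitz function~$N$, set $w(r):=r^ae^{-ar}$ and
\[
b_B(N)^2:=r_B^{2s-4}\iint_{2B\times2B}\frac{|N(x)-N(y)|^2}{|x-y|^{2+2s}}\,dx\,dy,\qquad b(N):=\sum_Bw(r_B)\,b_B(N).
\]
Note that $b_B(N)\lesssim\|\nabla N\|_{L^\infty(2B)}$.

\begin{proposition}\label{prop:expansion}
For each $\kappa<1$ there are $a$, $s$, and vector fields $k_P$ on $\C\smallsetminus\{0\}$, indexed by $P\in\R^2$ with $|P|\le\kappa$, such that
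\begin{equation}\label{eq:expansion}
\cE(\vartheta)=\frac18+\int k_P\cdot\nabla\vartheta+O\big(b(\vartheta-P\cdot y)^2\big)
\end{equation}
for all $\kappa$-Lipschitz functions~$\vartheta$. Moreover, $\int k_P=0$ and, for all multi-indices $\mu,\mu'$,
\begin{equation}\label{eq:k}
|\partial_P^{\mu}\partial_y^{\mu'}k_P(y)|\le C_{\mu,\mu'}|y|^{-2-|\mu'|}w(|y|).
\end{equation}
\end{proposition}

\begin{proof} See Section~\ref{subsec:expansion}. \end{proof}

\section{Summation over scales}\label{sec:sum}

\subsection{Proof of Theorem~\ref{thm:kesten}}
Let $\mathsf M(t):=M(v;\min\{\varepsilon,1/t\})$. Summing Proposition~\ref{prop:influence} over~$z$ with constant~$\ell$ gives $|m\frac d{dm}\log M|\lesssim1$. Hence $\mathsf M(t)\asymp\mathsf M(t')$ whenever $t\asymp t'$. For $\beta$ close to~$1$, the couplings $\beta J_z$ lie between those given by the constant masses $c(\beta-1)$ and $C(\beta-1)$. Griffiths' inequality and Lemma~\ref{lem:positive} thus give $M_\beta(v)\asymp\mathsf M((\beta-1)^{-1})$ for all $\beta\in(1,2]$. It remains to show that
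\begin{equation}\label{eq:kesten}
\mathsf M(R)\asymp\pi_1(v,R),\qquad R\ge1,
\end{equation}
and we may assume that $R$ is large.

For the upper bound on~$\mathsf M$, take $\ell\equiv2R/\varepsilon$ and decrease the mass in $B(v,2R)$ from $1/\ell$ to~$0$. All intermediate masses are admissible, so $\log M$ changes by~$O(1)$. The final magnetization is at most $\pi_1(v,R)$.

For the lower bound, use the masses $1/\ell_s$ with
\[
\ell_s(x):=\max\{s,\ \varepsilon(R-|x-v|)\},\qquad \varepsilon^{-1}\le s\le\varepsilon R.
\]
For $s=\varepsilon R$ the mass is constant. By Proposition~\ref{prop:influence},
\[
|\partial_s\log M(v;1/\ell_s)|\lesssim s^{-3}\int_{|x|\ge R-s/\varepsilon}\min\{(s/|x|)^{\frac32},(s/|x|)^3\}\,dx\lesssim R^{-1}.
\]
So $\mathsf M(\varepsilon R)$ is comparable to the magnetization for $s=\varepsilon^{-1}$. In that model the mass is nonnegative and equals~$\varepsilon$ outside $B(v,R)$. By Lemma~\ref{lem:positive}, with probability at least~$\frac12$ the annulus $B(v,4R)\smallsetminus B(v,3R)$ contains an open circuit around~$v$ that is connected to infinity. Conditioning on the outermost open circuit and on its exterior, we see that $v$ is connected to infinity with probability at least $\frac12\pi_1(v,4R)$. \qed

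\subsection{The average of the local exponent}
The next lemma is a statement about Lipschitz functions only.

\begin{lemma}\label{lem:average}
If $\vartheta$ is $\kappa$-Lipschitz, then for all $x_0\in\C$ and $0<t_0<R$,
\[
\int_{B(x_0,R)}\Big|\int_{t_0}^R\Big(\cE(\vartheta_{x,t})-\frac18\Big)\frac{dt}t\Big|\,dx\ \lesssim\ R^2 .
\]
\end{lemma}

\begin{proof}
Assume $x_0=0$ and $\vartheta(0)=0$. Let $\eta$ be a smooth radial probability density supported in the unit disc, $\eta_t=t^{-2}\eta(\cdot/t)$, $g=\nabla\vartheta$, and $g_t=\eta_t*g$. Apply~\eqref{eq:expansion}, with a slightly larger~$\kappa$, to $\vartheta_{x,t}$ and $P=g_t(x)$.

Truncating $\vartheta$ between $\pm\kappa(4R-|x|)_+$ keeps it $\kappa$-Lipschitz and does not change it in $B(0,2R)$. For $|x|,t\le R$, this changes the linear term and~$b$ by $O(e^{-cR/t})$, which is integrable against $dt/t$. We may therefore assume that $\|g\|\lesssim R$. Let $\tn{\cdot}$ denote the norm of $L^2(\C\times\R_+,dx\,dt/t)$.

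\emph{The quadratic term.} By Plancherel's theorem,
\[
\int b_B\big(\vartheta_{x,t}-g_t(x)\cdot y\big)^2dx\asymp\int|\widehat g(\xi)|^2\,b_B(N_{t\xi})^2d\xi,\qquad N_\xi(y):=\frac{e^{i\xi\cdot y}-i\widehat\eta(\xi)\,\xi\cdot y}{|\xi|}.
\]
For $|\xi|\le1$ one has $b_B(N_\xi)\lesssim(1+r_B)|\xi|$. For $|\xi|\ge1$ one has
\[
b_B(N_\xi)\lesssim\min\{1,(r_B|\xi|)^{s-1}\}+|\xi|^{-1}.
\]
Since $s<1$, it follows that $\tn{b_B}\lesssim(1+r_B+|\log r_B|)R$. Summing with the weights $w(r_B)$ gives $\tn b^2\lesssim R^2$.

\emph{The linear term.} Cut off $k_P$ smoothly in~$P$ and expand it in a Fourier series, so that $k_P=\sum_{n\in\mathbb Z^2}e^{in\cdot P}k^{(n)}$ for $|P|\le\kappa$. Each $k^{(n)}$ has mean zero and satisfies~\eqref{eq:k} with constants that decay faster than any power of~$|n|$. Up to such a constant, its Fourier transform is thus bounded by $\min\{|\xi|,|\xi|^{-1}\}^a$. Normalize this constant to~$1$ and set
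\[
p_t:=e^{in\cdot g_t},\qquad q_t(x):=\int k^{(n)}(y)\cdot g(x+ty)\,dy .
\]
It suffices to bound $\int_{t_0}^R\int p_tq_th\,dx\,dt/t$ by $O((1+|n|)R^2)$ whenever $|h|\le\mathbf 1_{B(0,R)}$.

Let $h_t=\eta_t*h$, $\alpha=a/4$, and $\Lambda_t=(t|\nabla|)^\alpha$. The integral is at most
\begin{equation}\label{eq:para}
\tn{\Lambda_t^{-1}q_t}\cdot\tn{\Lambda_t(p_th_t)}+\tn{\Lambda_t(p_tq_t)}\cdot\tn{\Lambda_t^{-1}(h-h_t)}.
\end{equation}
The first and the last factors are $O(R)$ by Plancherel's theorem. For the other two, write $\delta_yu_t(x)=u_t(x+ty)-u_t(x)$. The integral formula for $|\nabla|^\alpha$ gives
\[
\tn{\Lambda_tu_t}\lesssim\int\tn{\delta_yu_t}\,|y|^{-2-\alpha}dy.
\]
We have $|p_t|=1$, $|h_t|\le1$, and $|\delta_yp_t|\le|n||\delta_yg_t|\lesssim|n||y|$. By Plancherel's theorem again,
\begin{align*}
\tn{\delta_y(p_th_t)}&\le|n|\tn{\delta_yg_t}+\tn{\delta_yh_t}\lesssim(1+|n|)\min\{|y|,|y|^{\alpha/2}\}R,\\
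\tn{\delta_y(p_tq_t)}&\lesssim\tn{\delta_yq_t}+\min\{1,|n||y|\}\tn{q_t}\lesssim(1+|n|)\min\{|y|^{2\alpha},1\}R.
\end{align*}
Both bounds are integrable against $|y|^{-2-\alpha}dy$, so \eqref{eq:para} is $O((1+|n|)R^2)$.
\end{proof}

\subsection{John--Nirenberg inequality and the proof of Theorem~\ref{thm:main}}
Let $v(x)$ be a primary vertex nearest to~$x$, and set $f_R(x):=\log\big(R^{1/8}\pi_1(v(x),R)\big)$. By~\eqref{eq:kesten}, Lemma~\ref{lem:positive}, and Proposition~\ref{prop:compare}, for $R\ge\varepsilon^{-1}$ we have
\begin{equation}\label{eq:formula}
f_R(x)=-\int_{1/\varepsilon}^R\Big(\cE(\vartheta_{x,t})-\frac18\Big)\frac{dt}t+O(1).
\end{equation}
Lemma~\ref{lem:average} shows that, for every $r\ge1$, the average of $|f_r|$ over any square of side~$r$ is~$O(1)$.

We claim that $f_R-f_r$ has bounded oscillation on such a square for all $R\ge r$. By~\eqref{eq:kesten}, changing a radius by a bounded factor changes~$\pi_1$ by a bounded factor, so we may assume that $r$ and $R/r$ are large. Let $\pi_1(v;r,R)$ be the probability that $B(v,r)$ is connected to the wired boundary of $B(v,R)$. The domain Markov property gives $\pi_1(v,R)\lesssim\pi_1(v,r)\pi_1(v;r,R)$. Conditioning on the outermost open circuit in $B(v,4r)\smallsetminus B(v,2r)$ shows that, under any boundary conditions outside $B(v,4r)$,
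\begin{equation}\label{eq:any-bc}
\mathbb P[v\leftrightarrow\partial B(v,2r)]\gtrsim\pi_1(v,4r).
\end{equation}
Gluing two arms with a circuit in $B(v,2r)\smallsetminus B(v,r)$, we obtain
\[
\pi_1(v,R)/\pi_1(v,r)\asymp\pi_1(v;r,R).
\]
If $|v-v'|\lesssim r$, then $\pi_1(v;r,R)\le\pi_1(v';Cr,R/2)$ by monotonicity. This proves the claim.

Thus, on each square of side~$R$, the function~$f_R$ has bounded mean and bounded BMO norm. By the John--Nirenberg inequality~\cite{JN}, the part of the square where $|f_R|>\log\lambda$ has area $O(\lambda^{-c}R^2)$. Each vertex equals $v(x)$ on a disc of radius~$c$, so \eqref{eq:main} follows by covering~$B$ with such squares. The assertion on~$M_\beta$ follows from Theorem~\ref{thm:kesten}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:two-point}]
Let $r=|u-v|$. Then $\E[\sigma_u\sigma_v]\asymp\pi_1(u,r)\pi_1(v,r)$. Indeed, the upper bound follows by wiring two disjoint discs. For the lower bound, use~\eqref{eq:any-bc} to connect both vertices to $\partial B(u,4r)$ and add a circuit in $B(u,4r)\smallsetminus B(u,2r)$.

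At most $C\lambda^{-2}R^4$ pairs have $r\le R/\lambda$. For the others, replacing $r$ by~$R$ changes $\pi_1$ by a factor of at most $C\lambda^C$. Now apply Theorem~\ref{thm:main} with a small power of~$\lambda$ in place of~$\lambda$.
\end{proof}

\section{Proofs of Propositions~\ref{prop:influence}, \ref{prop:compare}, and \ref{prop:expansion}}\label{sec:proofs}

\subsection{The discrete Dirac operator}
A \emph{spinor}~$X$ assigns opposite real numbers to the two square roots~$\cX(e)$ of each edge vector $v^\bullet-v^\circ$. A \emph{twisted} spinor additionally changes sign around the fixed vertex $v\in G^\bullet$. On a quad~$z$, let $X_k$ be the value assigned to~$\cX_k$. The propagation equation is
\begin{equation}\label{eq:prop}
X_0+iX_2=e^{i\theta_z}(X_1+iX_3).
\end{equation}
The spinors $\Re\cX$ and $\Im\cX$ satisfy it; this is the meaning of~\eqref{eq:weights}, see~\cite[Sections~1.2 and~2.2]{Ch}.

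For an arbitrary spinor, let $p$ and $q$ be the left- and right-hand sides of~\eqref{eq:prop}. The real-linear map $L_zF:=\Re(F\cX_0)+i\Re(F\cX_2)$ has determinant~$\Delta_z$, so $L_z^TiL_z=L_ziL_z^T=\Delta_zi$. Define
\[
F_X(z):=L_z^{-1}\frac{p+q}2,\qquad DX(z):=\frac2{|z|}L_z^T(p-q)=\frac2{|z|}\sum_{k=0}^3(-1)^kX_k\overline{\cX}_k,
\]
and $D_mX:=DX-imF_X$. We regard these as functions that are constant on quads. With $\theta_z'$ in place of~$\theta_z$, equation~\eqref{eq:prop} reads $p-q=i\nu_z(p+q)$. By~\eqref{eq:mass}, this is exactly the equation $D_mX(z)=0$.

We record three consequences of the definitions. First,
\begin{equation}\label{eq:XF}
X_k=\Re(F_X(z)\cX_k)+O(|DX(z)|).
\end{equation}
Second, $X\mapsto F_X$ and $X\mapsto D_mX$ commute with multiplication by a Lipschitz function~$\chi$ up to local errors $O(|\nabla\chi||X|)$. Third,
\[
\sum_k(-1)^kX_kY_k=\tfrac12|z|\Re\big(F_X\overline{DY}+DX\overline{F_Y}\big)(z).
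\]
Each edge enters these sums twice with opposite signs. Hence, for square summable spinors of the same type,
\begin{equation}\label{eq:antisym}
\langle F_X,D_mY\rangle+\langle D_mX,F_Y\rangle=0.
\end{equation}

Let $|\nabla F|(z)$ be the largest jump of~$F$ across a side of~$z$. The next lemma relates~$D$ to the operator~\eqref{eq:D}.

\begin{lemma}\label{lem:consistency}
Let $X$ be square summable, $F=F_X$, and let $u\in H$ be of the same type as~$X$ (usual, or twisted at~$v$). Then
\[
|\langle F,(\cD+i)u\rangle+\langle DX,u\rangle|\lesssim\sum_z\big(|\nabla F|(z)+|DX(z)|\big)\,\|\nabla u\|_{L^2(B(z,C))}.
\]
\end{lemma}

\begin{proof}
We may take $u$ smooth and compactly supported. By Stokes' formula,
\[
\langle F,(\cD+i)u\rangle=\sum_z\Re\Big(\overline{F(z)}\oint_{\partial z}\overline u\,d\overline x+u\,d\vartheta\Big).
\]
Extend $\cQ$ linearly along edges. We first replace $d\vartheta$ by~$d\cQ$. For a vertex~$y$, let $u_y$ be the mean of~$u$ over $B(y,1)$; in the twisted case, put $u_y=0$ if $|y-v|\le1$. The function $\vartheta-\cQ$ is bounded and Lipschitz on edges. The trace and Poincar\'e inequalities, with \eqref{eq:hardy} near~$v$, therefore show that $\int_eu\,d(\vartheta-\cQ)$ equals the increment of $u_y(\vartheta-\cQ)(y)$ along~$e$, up to $O(\|\nabla u\|_{L^2(B(z,C))})$. The increments cancel around each quad. After we group the two quads adjacent to each edge, the errors are multiplied by jumps of~$F$.

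Let $u_e$ be the mean of~$u$ over~$e$, and let $Y(e)=\Re(u_e\cX(e))$. With $d\cQ$ in place of $d\vartheta$, the sum equals
\[
2\sum_z\sum_k(-1)^k\Re(F(z)\cX_k)Y_k=2\sum_z\sum_k(-1)^k\big(\Re(F(z)\cX_k)-X_k\big)Y_k .
\]
By~\eqref{eq:XF}, replacing $u_{e_k}$ on the right by the mean of~$u$ over~$z$ costs an admissible error. After this replacement, the terms containing $F(z)$ cancel on each quad and the others sum to $-\langle DX,u\rangle$.
\end{proof}

\subsection{Coercivity}
Fix an edge $e_*$ incident to~$v$. Call a square summable spinor \emph{regular} if it is a usual one, or if it is twisted and $X(e_*)=0$.

\begin{lemma}\label{lem:massless}
Every regular spinor satisfies $\|\nabla F_X\|\lesssim\|DX\|$.
\end{lemma}

\begin{proof}
Let $F=F_X$. For a vertex~$y$ with adjacent quads $z_1,\dots,z_n$ in counterclockwise order, put $A_y:=\sum_j\Im(\overline{F(z_{j-1})}F(z_j))$. Each edge is crossed in opposite directions around its two endpoints, so $\sum_yA_y=0$.

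Let $\alpha_j$ be the argument of~$\cX$ on the edge between $z_{j-1}$ and~$z_j$, chosen so that $\alpha_{j+1}-\alpha_j=\phi_{z_jy}$ and $\alpha_{n+1}=\alpha_1+\pi$. By~\eqref{eq:XF}, the \emph{defects} $\Re((F(z_j)-F(z_{j-1}))e^{i\alpha_j})$ are bounded by the nearby values of $C|DX|$.

Suppose first that the defects vanish. Then the function defined by $h(\alpha):=\Re(F(z_j)e^{i\alpha})$ on $[\alpha_j,\alpha_{j+1}]$ is continuous, and $F(z_j)e^{i\alpha}=h-ih'$. Since $h''=-h$ on each interval, integration by parts gives
\[
A_y=\sum_jh(\alpha_j)\big(h'(\alpha_j-)-h'(\alpha_j+)\big)=\int_{\alpha_1}^{\alpha_1+\pi}(h'^2-h^2)\,d\alpha .
\]
If $F$ does not branch at~$y$, then $h(\alpha+\pi)=-h(\alpha)$. By Wirtinger's inequality, $A_y>0$ unless all the values $F(z_j)$ are equal. The quadratic form $A_y$ does not change when a constant is added to~$F$, and the angles range over a compact set. Hence, for arbitrary defects,
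\[
A_y\ge c\sum_j|F(z_j)-F(z_{j-1})|^2-C\sum_j|DX(z_j)|^2 .
\]

At the branching vertex, let $\alpha_1$ correspond to~$e_*$. As $X(e_*)=0$, we may count $h(\alpha_1)$ among the defects. If all of them vanish, then $h$ is zero at both ends of the interval and $A_v\ge0$. Thus, for every $\delta>0$,
\[
A_v\ge-\delta\sum_j|F(z_j)|^2-C_\delta\sum_j|DX(z_j)|^2.
\]
Since $F$ changes sign around~$v$, we have $\sum_j|F(z_j)|^2\lesssim\|\nabla F\|^2$. Every edge has an endpoint other than~$v$, so summing over vertices with a small~$\delta$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:massive}
If $\varepsilon$ is small enough, then for all admissible masses and regular spinors,
\[
\|\nabla F_X\|+\|X/\ell\|\lesssim\|D_mX\|,
\]
with a constant independent of~$\varepsilon$.
\end{lemma}

\begin{proof}
Fix $K\ge1$. We claim that, for $\varepsilon\le\varepsilon(K)$, every regular~$X$ supported in a disc $B(x,K\ell(x))$ satisfies
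\begin{equation}\label{eq:local-gap}
\tfrac12(1-\kappa)\|F_X\|\le\ell(x)\|D_mX\|.
\end{equation}
Otherwise, take counterexamples with $\varepsilon\to0$, normalized by $\|F_X\|=\ell(x)$. Then $\|DX\|\lesssim1$, and $\|\nabla F_X\|\lesssim1$ by Lemma~\ref{lem:massless}. Rescale the plane by $\ell(x)\to\infty$. Along a subsequence, the functions~$F_X$ converge in~$L^2$ to a function $F\in H$ of norm~$1$, which is twisted if the branching point survives in the limit. The rescaled functions~$\vartheta$ converge, modulo constants, to a $\kappa$-Lipschitz function, and their gradients converge weakly. The rescaled masses are bounded and tend to~$1$ in measure. Lemma~\ref{lem:consistency} now gives $\|\cD F\|\le\frac12(1-\kappa)$, contrary to Lemma~\ref{lem:cont}.

Since $K\ell$ has a small Lipschitz constant, there is a partition of unity $\sum\chi_j^2=1$ subordinate to such discs, with bounded overlap and $|\nabla\chi_j|\lesssim(K\ell)^{-1}$. Applying \eqref{eq:local-gap} and~\eqref{eq:XF} to each $\chi_jX$, we get
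\[
\|X/\ell\|^2\lesssim\sum_j\|D_m(\chi_jX)\|^2\lesssim\|D_mX\|^2+K^{-2}\|X/\ell\|^2 .
\]
Choose $K$ large to absorb the last term. The gradient is then bounded by Lemma~\ref{lem:massless}.
\end{proof}

\subsection{Fermionic correlations and the proof of Proposition~\ref{prop:influence}}\label{subsec:green}
Let $m$ be admissible and let $\mathcal O=1$ or $\mathcal O=\sigma_v$. Fix a quad~$z$ with sides $e_0,\dots,e_3$. In a finite domain with plus boundary conditions, consider the Kadanoff--Ceva correlator
\[
X(e)=\E[\chi_e\chi_{e_0}\mathcal O]/\E[\mathcal O],\qquad \chi_e=\mu_{v^\circ(e)}\sigma_{v^\bullet(e)} .
\]
We use its standard properties; see \cite{KC}, \cite[Sections~1.2 and~2.1]{Ch}, or \cite[Section~2]{CHI}. It is a spinor, twisted when $\mathcal O=\sigma_v$, except that it takes the opposite values $\pm1$ at~$e_0$ when seen from the two adjacent quads. It satisfies the propagation equation with the angles~$\theta'$ on every quad, and $|X|\le1/\E[\mathcal O]$. Seen from~$z$, one can take
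\[
X_0=1,\qquad X_3=-\mathsf e,\qquad \mathsf e:=\E[\sigma_{v_0^\bullet}\sigma_{v_1^\bullet}\mathcal O]/\E[\mathcal O].
\]
Since $M(v;m)>0$, a subsequential limit gives a bounded correlator with the same properties in the infinite-volume plus state.

Assign the value $X_0=-1$ to the edge~$e_0$. We obtain a true spinor with $D_mX=0$ off~$z$. On~$z$ the quantity $p$ has dropped by~$2$, so, with $\nu=\nu_z$,
\begin{equation}\label{eq:source}
|z|\,D_mX(z)=-4L_z^T(1-i\nu),\qquad L_zF_X(z)=\frac{1+iX_2}{1+i\nu}-1=\frac{i(X_2-\nu)}{1+i\nu}.
\end{equation}
Using $e_2$ instead of~$e_0$ gives the linearly independent source $-4L_z^Ti(1-i\nu)$. Thus the equation $D_mX=f$ has a bounded solution of each type for every finitely supported~$f$.

These solutions are square summable. To see this, set $X(e_*)$ to zero and apply Lemma~\ref{lem:massive} to $(1+|x|/n)^{-2}X$. For large~$n$ the commutator is absorbed, because $\ell$ is bounded, and we let $n\to\infty$.

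Write $F_X=\sG f$ in the usual case and $F_X=\sG^\times f$ in the twisted one. By~\eqref{eq:antisym}, square summable solutions are unique and both operators are antisymmetric. So the diagonal values of their kernels have the form $i\mathsf g_z$ and $i\mathsf g_z^\times$ with real $\mathsf g_z,\mathsf g_z^\times$. By~\eqref{eq:source}, each of these numbers equals $(\nu-X_2)/(4\Delta_z(1+\nu^2))$ for the corresponding~$\mathcal O$, and the propagation equation gives $X_2=(\sin\theta_z'-\mathsf e)/\cos\theta_z'$. On the other hand, $\partial\log M/\partial J_z$ is the difference of the two values of~$\mathsf e$, and
\[
\partial m_z/\partial J_z=4\Delta_z(1+\nu^2)\cos\theta_z'/|z|.
\]
We arrive at the exact formula
\begin{equation}\label{eq:trace}
\frac{\partial\log M(v;m)}{\partial m_z}=|z|\,(\mathsf g_z^\times-\mathsf g_z).
\end{equation}

A twisted function satisfies $\|F\|_{L^2(B(v,r))}\lesssim r\|\nabla F\|$ for $r\ge1$, by the Poincar\'e inequality on the double cover. Among the sources supported in $B(v,r)$, those that produce a regular spinor form a subspace of codimension at most one. Lemma~\ref{lem:massive} and~\eqref{eq:trick} therefore give
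\begin{equation}\label{eq:Gx}
\|\mathbf 1_{B(v,r)}\sG^\times\mathbf 1_{B(v,r)}\|\lesssim\min\{r,\sup\ell\}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:influence}]
For bounded~$d$ the estimate follows from the finite energy property, so let $d$ be large. Write $\ell_z=\ell(z)$. Let $B=B(z,r)$ with $r=\frac18\min\{d,\ell_z\}$, and let $Z=\mathbf 1_B(\sG^\times-\sG)\mathbf 1_B$. The kernel of~$Z$ solves the homogeneous equation in each variable. Applying Lemma~\ref{lem:holder} twice gives $|\mathsf g_z^\times-\mathsf g_z|\lesssim r^{-2}\|Z\|$.

If $d\le\ell_z$, then H\"older's inequality and the embedding of $H^1$ into $L^4$ on $B(z,\ell_z)$ give
\[
\|F\|_{L^2(B)}\lesssim(d\ell_z)^{1/2}(\|\nabla F\|+\|F/\ell\|).
\]
With Lemma~\ref{lem:massive} and~\eqref{eq:Gx}, this yields $\|Z\|\lesssim(d\ell_z)^{1/2}$, as required.

If $d\ge\ell_z$, let $f$ be supported in~$B$ with $\|f\|=1$, and let $X$ be the usual solution of $D_mX=f$. The weight $\omega(y)=(1+\varepsilon|y-z|/\ell_z)^4$ satisfies $|\nabla\omega|\le4\varepsilon\omega/\ell$. For small~$\varepsilon$, Lemma~\ref{lem:massive} applied to $\min\{\omega,n\}X$ gives $\|\omega X/\ell\|\lesssim1$. This is our last condition on~$\varepsilon$.

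Let $\chi$ be a cutoff equal to~$1$ on $B(z,d/4)$ and supported in $B(z,d/2)$. We may view $\chi X$ as a twisted spinor, and $D_m(\chi X)=f+h$ with $\|h\|\lesssim(\ell_z/d)^4$. Thus $Zf=-\mathbf 1_B\sG^\times h$, and \eqref{eq:Gx} gives $\|Z\|\lesssim d(\ell_z/d)^4$, as required.

The bound on~$\gamma$ follows by the same argument with $\ell=1$ and $d=|x|$, using Lemmas~\ref{lem:cont} and~\ref{lem:nuclear} in place of Lemmas~\ref{lem:massive} and~\ref{lem:holder}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:compare}}\label{subsec:compare}
A bounded translation of~$\vartheta$ preserves~\eqref{eq:theta}, so we may assume that $x=v=0$. Let $\cG_m^\times$ be the twisted Green operator of $\cD+i-im$, obtained by rescaling the operator $\cG^\times$ of~$\vartheta_{0,t}$. We let $\sG^\times$ act on~$L^2$ by first averaging over quads. We claim that
\begin{equation}\label{eq:close}
\|\sG^\times-\cG_m^\times\|\lesssim t^{1-a}\quad\text{as operators on }L^2(\{|x|\ge t^{1/2}\}).
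\end{equation}

By~\eqref{eq:trick}, it suffices to bound $\langle(\sG^\times-\cG_m^\times)f,f'\rangle$ for unit vectors $f,f'$ of this space such that $u=\cG_m^\times f'$ belongs to~$H$. Then $\|\nabla u\|\lesssim1$. Apply Lemma~\ref{lem:cont} to $\omega u$, where $\omega$ is a bounded truncation of $\max\{1,(t^{1/2}/|x|)^{4a}\}$. For small~$a$ the commutator is absorbed by~\eqref{eq:hardy}, and we obtain
\[
\|\nabla u\|_{L^2(|x|\le Ct^{1/4})}\lesssim t^{-a}.
\]
Let $X$ be the spinor with $F_X=F=\sG^\times f$. By~\eqref{eq:Gx}, $\|X\|\lesssim t$ and $\|DX\|\lesssim1$. Applying Lemma~\ref{lem:massless} to~$X$ cut off near the origin gives $\|\nabla F\|_{L^2(|x|\ge t^{1/4})}\lesssim t^{3/4}$. Split the error in Lemma~\ref{lem:consistency} at radius~$t^{1/4}$. Averaging~$f$ over quads changes $\langle f,u\rangle$ by $O(\|\nabla u\|)$, so
\[
\langle F,f'\rangle=\langle F,(\cD+i-im)u\rangle=-\langle f,u\rangle+O(t^{1-a}+t^{3/4}).
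\]
As $-\langle f,u\rangle=\langle\cG_m^\times f,f'\rangle$, this proves~\eqref{eq:close}. For usual functions $\|\nabla F\|\lesssim1$, and the same computation gives $\|\sG-\cG_m\|\lesssim1$.

Now rescale by~$t$. Near a point~$y$ with $|y|\ge2t^{-1/2}$, the discrete and the continuous versions of the kernel~$E$ differ by $O(t^{-a})$ in operator norm. By Lemmas~\ref{lem:nuclear} and~\ref{lem:holder}, both are H\"older continuous above the mesh size, with some exponent $\alpha>0$ and a constant $O((|y|+|y|^{-1})^C)$. Testing them against a disc of radius $\delta\ge1/t$ around~$y$, we see that their diagonal values differ by at most
\[
Ct^{-a}\delta^{-2}+C(|y|+|y|^{-1})^C\delta^\alpha .
\]
Take $\delta=t^{-a/4}$ and integrate over $t^{-a'}\le|y|\le t^{a'}$ with $a'$ small enough. The result is a negative power of~$t$. By Proposition~\ref{prop:influence}, the remaining~$y$ contribute $O(t^{-a'/2})$ to both integrals. Together with~\eqref{eq:trace}, this proves the proposition. \qed

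\subsection{Proof of Proposition~\ref{prop:expansion}}\label{subsec:expansion}
In this section constants depend on~$\kappa$ only. A subscript~$P$ marks the objects associated with the linear function $P\cdot y$.

\subsubsection{Step (i): planes}
On the square lattice one can take $\vartheta=0$. The Onsager--Yang formula $M=(1-\sinh^{-4}2J)^{1/8}$, see~\cite{Yang}, shows that $m\frac d{dm}\log M\to\frac18$ as $m\to0$. So $\cE(0)=\frac18$ by Proposition~\ref{prop:compare}.

For $P=e^{i\alpha}\tanh2h$, set
\[
\Gamma u:=u\cosh h-e^{-i\alpha}\overline u\sinh h,\qquad S:=(1-|P|^2)^{-1/2}(\mathrm{Id}-PP^T)^{1/2},
\]
and $\cU u:=\Gamma u\circ S$, $\cU'f:=\Gamma^{-1}f\circ S$. The matrices $\Gamma$ and~$S$ depend smoothly on~$P$. A direct computation, which a rotation reduces to $\alpha=0$, gives
\[
\cD_P\,\cU=\cU'\cD_0,\qquad i\,\cU=\cU'i,\qquad \langle\cU u,\cU'f\rangle=\langle u,f\rangle/\det S.
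\]
Hence $i\cG_P$ and $i\cG_P^\times$ are conjugate to $i\cG_0$ and $i\cG_0^\times$ by~$\cU'$. Since $-2\cE=\int\tr(iE(x,x))\,dx$, we conclude that $\cE(P\cdot y)=\frac18$ for all~$P$.

Fix a smooth twisted function with compact support in $\C\smallsetminus\{0\}$ whose scalar product with $\varphi_0=x^{-1/2}e^{-|x|}$ is~$1$. Let $f_*$ be its image under $(\det S)\,\cU'$, and let $\varphi_P=\cU\varphi_0$. Then $\langle f_*,\varphi_P\rangle=1$.

\subsubsection{Step (ii): local norms}
Let $N=\vartheta-P\cdot y$, $b=b(N)$, and $b_B=b_B(N)$. Set $V\psi:=\{\psi,N\}$, so that $\cD=\cD_P+V$. Choose a smooth partition of unity~$\chi_B$ subordinate to the Whitney discs, and put $V_B\psi:=V(\chi_B\psi)$. Then $\sum_BV_B=V$ strongly, as operators from $L^2$ to~$H^*$.

We write $r,r'$ for the radii of $B,B'$. \emph{All local norms are computed after rescaling the disc to unit size by an isometry of $L^2$. We omit powers of $1+r+r'$;} at the end they are absorbed by decreasing~$a$.

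Let $p>2$ be given by Lemma~\ref{lem:meyers}. Choose $s\in(\frac12,1)$ so that $H^s\subset L^q$, where $\frac1q=\frac12-\frac1p$. Then $V_B$ and $V_B^T$ have norm $O(b_B/r)$ as maps
\begin{equation}\label{eq:V}
W^{1,p}(B)\to H^{-1}\qquad\text{and}\qquad C^2(B)\to H^{-1/2}.
\end{equation}
For the first bound, integrate by parts so that $N$ minus a constant multiplies the product of two gradients, and use H\"older's inequality. For the second, use the fact that $\nabla N\in H^{s-1}\subset H^{-1/2}$ locally.

If $f$ is supported in $90B$ and has local $H^{-1}$ norm~$1$, then the Hardy and Sobolev inequalities give
\begin{equation}\label{eq:dual}
\|f\|_{H^*}\lesssim r\ \text{ (twisted case)},\qquad \|f\|_{H^*}\lesssim r^{0.9}\ \text{ (usual case)}.
\end{equation}

\subsubsection{Step (iii): a right inverse on $H^*$}
The operator $\cG^\times$ does not act on~$H^*$, so we cannot expand it directly. By Lemma~\ref{lem:cont}, the twisted map $\cD:L^2\to H^*$ is onto, and $\dist(\psi,\R\varphi)\lesssim\|\cD\psi\|_{H^*}$. Suppose that $\varphi$ can be normalized so that
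\begin{equation}\label{eq:norm}
\langle f_*,\varphi\rangle=1,\qquad\|\varphi\|\lesssim1.
\end{equation}
Then $\|\psi\|\lesssim\|\cD\psi\|_{H^*}+|\langle f_*,\psi\rangle|$ for all $\psi\in L^2$, and $\cD$ has a bounded inverse $\cR:H^*\to f_*^\perp$. The antisymmetry of~$\cG^\times$ gives
\begin{equation}\label{eq:R}
\cG^\times=\cR-\varphi\otimes\xi,\qquad \xi:=\cG^\times f_*=\cR f_*,\qquad \cR\cD=1-\varphi\otimes f_* .
\end{equation}
Let $\rho(x)=\min\{|x|,1\}$. If $a$ is small, then every positive weight with $|\nabla\omega|\le2a\omega/\rho$ satisfies
\begin{equation}\label{eq:weight}
\|\omega\cR f\|\lesssim\|\omega f\|_{H^*}\lesssim\|\rho\omega f\|.
\end{equation}
Indeed, truncate $\omega$ from above and below and apply the previous inequality to $\psi=\omega\cR f$. The commutator term, by~\eqref{eq:hardy}, and the term $\langle f_*,\psi\rangle$ are both $O(a\|\psi\|)$. In the same way, if $|\nabla\omega|\le2a\omega$, then $\omega\cG\omega^{-1}$ is bounded from $H^*$ to~$L^2$ and from $L^2$ to~$H$.

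Condition~\eqref{eq:norm} holds for planes. By the explicit formula for~$\varphi_P$ and by~\eqref{eq:weight}, both $\psi=\varphi_P$ and $\psi=\xi_P$ satisfy
\begin{equation}\label{eq:modes}
\|\rho^{-a}e^{a|x|}\psi\|\lesssim1,\qquad\text{and hence}\qquad\|\psi\|_{W^{1,p}(B)}\lesssim w(r).
\end{equation}
From \eqref{eq:V} and~\eqref{eq:dual} we get $\|V\varphi_P\|_{H^*}+\|V\xi_P\|_{H^*}\lesssim b$. In particular, $\dist(\varphi_P,\R\varphi)\lesssim b$, so \eqref{eq:norm} holds when $b$ is small. We may assume that it is: otherwise \eqref{eq:expansion} follows from the boundedness of~$\cE$ and from~\eqref{eq:k}, which concerns planes only.

With $W:=V-V\cR V$, the resolvent identity gives
\begin{equation}\label{eq:resolvent}
\cR-\cR_P=-\cR_PW\cR_P,\quad \varphi-\varphi_P=-\cR_PW\varphi_P,\quad \xi-\xi_P=-\cR_PW\xi_P .
\end{equation}
The last two functions have norm~$O(b)$.

\subsubsection{Step (iv): expansion of the trace}
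Let $\zeta$ be a smooth cutoff to a wide annulus around~$0$, with $|\nabla^j\zeta|\le C_j|x|^{-j}$. Let $Af:=i\zeta\cdot\eta_\delta*(\zeta f)$, where $\eta_\delta$ is a mollifier and $\delta$ is much smaller than the inner radius of the annulus. The operator~$A$ is of trace class on both usual and twisted functions. It is uniformly bounded in the weighted $L^2$ norms and the local $C^j$ norms used below. By the continuity of~$E$ and the integrability of~$\gamma$,
\[
\Tr[A\cG^\times]-\Tr[A\cG]\to-2\cE(\vartheta)\quad\text{as $\delta\to0$ and then $\zeta\to1$.}
\]
Define two operators that do not depend on~$N$:
\[
K:=\cG_PA\cG_P,\qquad K^\times f:=\cR_PA\cR_Pf-\varphi_P\langle\xi_P,A\cR_Pf\rangle-\xi_P\langle A\varphi_P,\cR_Pf\rangle .
\]
By \eqref{eq:R}, \eqref{eq:resolvent}, and the cyclicity of the trace,
\begin{equation}\label{eq:traces}
\begin{aligned}
\Tr[A(\cG^\times-\cG_P^\times)]&=-\sum_B\Tr[K^\times V_B]+\sum_{B,B'}\Tr[\cR V_{B'}K^\times V_B]+O(b^2),\\
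\Tr[A(\cG-\cG_P)]&=-\sum_B\Tr[KV_B]+\sum_{B,B'}\Tr[\cG V_{B'}KV_B].
\end{aligned}
\end{equation}
We need the following bounds, uniformly in~$A$.
\begin{enumerate}
\item[(a)] From $H^{-1}(B)$ to $H^1(B')$, the norms of $K^\times$ and~$K$ are, respectively,
\[
O\big(r(rr')^ae^{-a\dist(2B,2B')}\big)\quad\text{and}\quad O\big((rr')^{0.9}e^{-a\dist(2B,2B')}\big).
\]
\item[(b)] On $L^2(70B)$, one has $\|\cR-\cG\|\lesssim r^{0.9}e^{-2ar}$.
\item[(c)] On $40B\times40B$, the kernel of $K^\times-K$ is smooth, and each of its $C^j$ norms is $O(r\,w(r)^2)$.
\end{enumerate}

To prove~(a) for $\cR_PA\cR_P$, put $\omega_\pm=\rho^{\pm a}e^{a\dist(x,2B)}$. Use \eqref{eq:weight} with~$\omega_+$ for the right factor and with~$\omega_-$ for the left one; this is possible since $\rho\omega_-\le\omega_+$. The factor~$r$ comes from~\eqref{eq:dual}, and Lemma~\ref{lem:meyers} upgrades the resulting $L^2(2B')$ bound to $H^1(B')$. For the two rank-one terms, use \eqref{eq:modes} and \eqref{eq:weight} with $\omega=\rho^ae^{-a|x|}$. This also bounds them by $O(r\,w(r)w(r'))$. The bound on~$K$ follows from the weighted estimates for~$\cG_P$ and from \eqref{eq:dual} used on both sides.

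For bounded~$r$, (b) follows from~\eqref{eq:dual}. For large~$r$, let $\chi$ be a cutoff equal to~$1$ on $80B$ and supported in $90B$, hence away from the support of~$f_*$. If $f$ is supported in $70B$, then $\chi\cG f-\cR f=\cR[\cD,\chi]\cG f$. The right-hand side has norm $O(e^{-10ar}\|f\|)$.

For~(c), let $Z=\cR_PA\cR_P-\cG_PA\cG_P$. For bounded~$r$, its norm on $L^2(50B)$ is $O(r\,w(r)^2)$ by the proof of~(a). For large~$r$, the same bound follows by applying the proof of~(b) twice, since $\cG_Pf$ is exponentially small outside $60B$. Locally, by~\eqref{eq:R},
\[
\cD_PZ=A(\cR_P-\cG_P),\qquad Z\cD_P=(\cR_P-\cG_P)A-\cR_PA\varphi_P\otimes f_*,
\]
while $\cD_P(\cR_P-\cG_P)=0$ and $(\cR_P-\cG_P)\cD_P=-\varphi_P\otimes f_*$. These are elliptic systems with constant coefficients for the kernels. Interior regularity and~(b) bound the derivatives of $\cR_P-\cG_P$, and then those of~$Z$. The factors of the rank-one terms likewise solve equations $\cD_Pu=f$ with smooth~$f$ that obey the same weighted bounds. This proves~(c).

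\subsubsection{Step (v): the quadratic remainder}
We claim that for all Whitney discs $B,B'$,
\begin{equation}\label{eq:block}
\big|\Tr[\cR V_{B'}K^\times V_B]-\Tr[\cG V_{B'}KV_B]\big|\lesssim w(r)w(r')\,b_Bb_{B'} .
\end{equation}
For an operator~$Z$ from $B'$ to~$B$, let $\|Z\|_*$ be the infimum of
\[
\sum_n\|u_n\|_{W^{1,p}(B)}\|u_n'\|_{W^{1,p}(B')}
\]
over the representations $Z=\sum_nu_n\otimes u_n'$. By~\eqref{eq:V}, for $K'=K$ or $K'=K^\times$,
\begin{equation}\label{eq:typeI}
|\Tr[ZV_{B'}K'V_B]|\lesssim\frac{b_Bb_{B'}}{rr'}\,\|Z\|_*\,\|K'\|_{H^{-1}(B)\to H^1(B')} .
\end{equation}

Suppose first that $10B\cap10B'=\varnothing$, so that $\dist(2B,2B')\ge r+r'$. Lemma~\ref{lem:nuclear} and~\eqref{eq:dual} give
\[
\|\cG\|_*\lesssim\min\{r,r'\}^{0.9},\qquad\|\cR\|_*\lesssim r'.
\]
The lemma applies to~$\cR$ directly if $f_*$ vanishes on~$4B'$. Otherwise $r'\asymp1$; then we write $\cR=\cG^\times+\varphi\otimes\xi$ and bound the last term by Lemma~\ref{lem:meyers}. Now (a) and~\eqref{eq:typeI} bound each of the two traces in~\eqref{eq:block} separately.

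Suppose next that $10B\cap10B'\ne\varnothing$. Then $r\asymp r'$ and $4B'\subset40B$. The difference in~\eqref{eq:block} equals
\[
\Tr[(\cR-\cG)V_{B'}KV_B]+\Tr[\cR V_{B'}(K^\times-K)V_B].
\]
Treating $f_*$ as above, we get $\|\cR-\cG\|_*\lesssim r^{0.9}e^{-2ar}$ from (b) and Lemma~\ref{lem:nuclear}. So the first term is $O(r^{0.7}e^{-2ar}b_Bb_{B'})$.

For the second term, use~(c) and a Fourier expansion to write $K^\times-K=\sum_nh_n'\otimes h_n$ on $B'\times B$, with $\sum_n\|h_n'\|_{C^2}\|h_n\|_{C^2}\lesssim r\,w(r)^2$. The trace becomes
\[
\sum_n\langle V_B^Th_n,\cR V_{B'}h_n'\rangle.
\]
By \eqref{eq:dual} and Lemma~\ref{lem:meyers}, $\cR$ locally maps $H^{-1}$ to~$L^2$ and $L^2$ to~$H^1$ with norm~$O(r)$. By interpolation, it maps $H^{-1/2}$ to $H^{1/2}$ with norm~$O(r)$. The second bound in~\eqref{eq:V} shows that the trace is $O(w(r)^2b_Bb_{B'})$. This proves~\eqref{eq:block}.

\subsubsection{Step (vi): conclusion}
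Subtract the two lines of~\eqref{eq:traces}, sum~\eqref{eq:block}, and let $A\to i$. By~(c), the local kernels of $K^\times-K$ converge with all derivatives to the kernel $\mathcal K_P$ defined by $A=i$. Using Step~(i) and dominated convergence, we obtain
\[
\cE(\vartheta)=\frac18-\frac12\int\tr\{\mathcal K_P(x,\cdot),N\}(x)\,dx+O(b^2).
\]
The middle term has the form $\int k_P\cdot\nabla N$, where $k_P$ is built from first derivatives of $\mathcal K_P$ on the diagonal. Our choice of~$f_*$ gives $\mathcal K_P=\cU\mathcal K_0\,\cU'^{-1}$. Hence (c), together with the smoothness of $\Gamma$ and~$S$ in~$P$, implies~\eqref{eq:k}.

Finally, apply the expansion to $\vartheta=P'\cdot y$ with $P'$ close to~$P$. It gives $(P'-P)\cdot\int k_P=O(|P'-P|^2)$. Therefore $\int k_P=0$, and we may replace $\nabla N$ by~$\nabla\vartheta$. \qed

\renewcommand{\thesection}{A}
\section{Appendix}

We collect the local regularity estimates used above. In the first two lemmas, $B$ and~$B'$ are arbitrary discs of radii $r$ and~$r'$. Norms are rescaled as in Section~\ref{subsec:expansion}, and constants may grow polynomially with the radii. The first lemma is a version of Meyers' estimate~\cite{Mey}.

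\begin{lemma}\label{lem:meyers}
There is $p=p(\kappa)>2$ such that, for $q\in\{2,p\}$ and $u\in L^2(2B)$,
\[
\|u\|_{W^{1,q}(B)}\lesssim\|u\|_{L^2(2B)}+r\|\cD u\|_{L^q(2B)} .
\]
\end{lemma}

\begin{proof}
After rescaling, $r\cD$ differs from an operator of the form~\eqref{eq:D} by the constant $i(1-r)$. The Fourier multiplier $\nabla\cD_0^{-1}$ has norm at most~$1$ on~$L^2$ and is bounded on~$L^4$. By interpolation, its norm on~$L^p$ is less than~$1/\kappa$ for some $p>2$. A Neumann series then inverts~\eqref{eq:D} from $W^{1,q}$ to~$L^q$. These inverses agree with the inverse from $H^{-1}$ to~$L^2$ given by Lemma~\ref{lem:cont}. Apply them to $\chi u$ for a cutoff~$\chi$, first with $q=2$ and then, after the Sobolev embedding, with $q=p$.
\end{proof}

\begin{lemma}\label{lem:nuclear}
Let $Z:L^2(4B')\to L^2(4B)$ be bounded. Suppose that the ranges of $Z$ and~$Z^T$ consist of solutions of $\cD u=0$. Then $Z=\sum_nu_n\otimes u_n'$ on $B\times B'$, with
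\[
\sum_n\|u_n\|_{W^{1,p}(B)}\|u_n'\|_{W^{1,p}(B')}\lesssim\|Z\|.
\]
In particular, the kernel of~$Z$ has H\"older norm $O(\|Z\|)$ on $B\times B'$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:meyers}, restriction from $4B$ to $2B$ maps the closed subspace of $L^2$ solutions boundedly into~$L^\infty$. It is therefore a Hilbert--Schmidt operator into $L^2(2B)$. The restriction of~$Z$ to $2B\times2B'$ contains two such factors, so its trace norm is $O(\|Z\|)$. Its singular vectors are solutions, and we apply Lemma~\ref{lem:meyers} to them.
\end{proof}

The discrete estimate follows from Widman's hole-filling argument~\cite{Wid}.

\begin{lemma}\label{lem:holder}
Let $r\ge C$, and let a usual spinor satisfy $D_mX=0$ in $B(x,2r)$, where $0\le m_z\lesssim1/r$. Normalize $F=F_X$ by $\|F\|_{L^2(B(x,2r))}=r$. Then, for some $\alpha=\alpha(c_0)>0$ and all quads $z,z'$ in $B(x,r)$,
\[
|F(z)|\lesssim1,\qquad|F(z)-F(z')|\lesssim(|z-z'|/r)^\alpha .
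\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem:massless}, applied to a cutoff of~$X$, gives $\|\nabla F\|_{L^2(B(x,3r/2))}\lesssim1$. By the discrete Sobolev inequality, $\|F\|_{L^4(B(x,4r/3))}\lesssim r^{1/2}$.

For $y\in B(x,r)$ and $C\le s\le r/12$, let $I(s)=\|\nabla F\|^2_{L^2(B(y,s))}$. Let $F_0$ be the mean of~$F$ over $B(y,4s)\smallsetminus B(y,s)$. Let $\chi$ be a cutoff equal to~$1$ on $B(y,2s)$ and supported in $B(y,3s)$. Applying Lemma~\ref{lem:massless} to $\chi\cdot(X-\Re(F_0\cX))$ and using the Poincar\'e inequality in the annulus, we find
\[
I(s)\lesssim I(4s)-I(s)+r^{-2}\|F\|^2_{L^2(B(y,4s))}\lesssim I(4s)-I(s)+s/r .
\]
Thus $I(s)\le(1-c)I(4s)+Cs/r$, and iteration gives $I(s)\lesssim(s/r)^{2\alpha}$. The claim follows by comparing the means of~$F$ over dyadic discs.
\end{proof}

\end{document}
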